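\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\St}{\operatorname{St}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\numberwithin{equation}{section}

\title[Tournaments and closed subgroups]{The Hrushovski property for
  tournaments and closed subgroups of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We prove that the class of finite tournaments has the Hrushovski
  property, which answers a question of Herwig and Lascar. More
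  generally, for a set $L$ of primes, the finite $L$-hypertournaments
  have this property exactly when at least two primes lie outside
  $L$. The proof rests on a description of the finitely generated
  subgroups of a free group that are closed in the pro-$\V$ topology,
  where $\V$ is any extension-closed pseudovariety involving at least
  two primes. As a corollary, we obtain an algorithm that computes
  pro-solvable closures.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{partial automorphism} of a structure is an isomorphism between
two of its substructures. Hrushovski \cite{hru} proved that every
finite graph is an induced subgraph of a finite graph in which all its
partial automorphisms extend to automorphisms. A class of finite
structures has the \emph{Hrushovski property}, or \emph{EPPA}, if each
of its members $M$ is a substructure of a member $M'$ such that every
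partial automorphism $\varphi$ of $M$ extends to an automorphism
$\hat\varphi$ of $M'$. Following Siniora and Solecki \cite{ss}, we say
that the extensions are \emph{coherent} if
$\widehat{\psi\varphi}=\hat\psi\hat\varphi$ whenever the range of
$\varphi$ equals the domain of $\psi$.

Herwig and Lascar \cite{hl} established the Hrushovski property for a
wide range of relational classes. Their methods do not reach
tournaments. The automorphism group of a finite tournament has odd
order, so one cannot complete partial bijections to arbitrary
permutations.

\begin{question}[Herwig and Lascar \cite{hl}]\label{q1}
  Do finite tournaments have the Hrushovski property?
\end{question}

Huang, Pawliuk, Sabok and Wise \cite{hpsw} studied this question for
$L$-hypertournaments, where $L$ is a set of primes and $L=\{2\}$ gives
tournaments (see Section \ref{sec:eppa}). Assuming that some prime
lies outside $L$, they extended every family of partial automorphisms
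whose domains are pairwise disjoint and whose ranges are pairwise
disjoint. They also showed that the Hrushovski property fails when
exactly one prime lies outside $L$. Hubi\v{c}ka, Jahel,
Kone\v{c}n\'y and Sabok \cite{hjks} proved the property for
$n$-partite and for semigeneric tournaments. Question \ref{q1} and its
coherent version appear in the survey \cite{hk}, and the question is
stated as open in the recent papers \cite{eg,kon}. (The negative
results of \cite{kon} concern a different notion of hypertournament.)

We answer Question \ref{q1} in the affirmative, and we settle its
analogue for every $L$.

\begin{theorem}\label{main}
  Let $L$ be a set of primes. The class of finite
  $L$-hypertournaments has the Hrushovski property if and only if at
  least two primes lie outside $L$. In that case the extensions can be
  chosen coherent. In particular, finite tournaments have the
  Hrushovski property.
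\end{theorem}

Siniora \cite{siniora} proved that a positive answer to Question
\ref{q1} is equivalent to the existence of ample generics in the
automorphism group of the random tournament. Combining Theorem
\ref{main} with this and with results of Kechris and Rosendal
\cite{kr} and of Siniora and Solecki \cite{ss}, we get the following.

\begin{corollary}
  The automorphism group of the random tournament has ample generics,
  the automatic continuity property, the small index property and a
  dense locally finite subgroup.
\end{corollary}

Question \ref{q1} has a reformulation in terms of the free group
$F_n$. By an \emph{extension-closed pseudovariety} we mean a class
$\V$ of finite groups closed under subgroups, quotients and
extensions. The normal subgroups $N$ with $F_n/N\in\V$ form a basis at
the identity for the \emph{pro-$\V$ topology} on $F_n$. The groups
whose orders involve only primes from a given set $P$ yield the
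\emph{pro-$P$ topology}, which is called \emph{odd-adic} when $P$ is
the set of odd primes. A subgroup $H$ is \emph{closed under $l$-roots}
if $g^l\in H$ implies $g\in H$. Herwig and Lascar showed that Question
\ref{q1} is equivalent to the following one.

\begin{question}[Herwig and Lascar \cite{hl}]\label{q2}
  If a finitely generated subgroup of $F_n$ is closed under square
  roots, must it be closed in the odd-adic topology?
\end{question}

The answer was known to be positive for cyclic subgroups \cite{hpsw}
and, by work of Etedadialiabadi and Gao \cite{eg}, for certain
subgroups of the form $\langle a,w^{-1}aw\rangle$ in the free group on
$a$ and $b$. We prove that it is positive in general.

\begin{theorem}\label{roots}
  Let $P$ be a set of at least two primes. A finitely generated
  subgroup of $F_n$ is closed in the pro-$P$ topology if and only if
  it is closed under $l$-roots for every prime $l\notin P$.
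\end{theorem}

Two primes are needed: \cite{hpsw} contains a finitely generated
malnormal subgroup of $F_2$ that is closed in no pro-$p$ topology,
although malnormal subgroups are closed under all roots. Theorem
\ref{roots} is a special case of the next result.

\begin{theorem}\label{closed}
  Let $\V$ be an extension-closed pseudovariety containing $\Z/p\Z$
  and $\Z/q\Z$ for two distinct primes $p$ and $q$. For a finitely
  generated subgroup $H\le F_n$ the following are equivalent:
  \begin{itemize}
  \item[(i)] $H$ is closed in the pro-$\V$ topology,
  \item[(ii)] for every finite set $I$ of right cosets of $H$, the
    permutation group induced on $I$ by its setwise stabilizer in
    $F_n$ belongs to $\V$.
  \end{itemize}
\end{theorem}

Finitely generated subgroups of $F_n$ are closed in the profinite
topology by Hall's theorem \cite{hall}, and their pro-$p$ closures can
be computed by an algorithm of Ribes and Zalesskii \cite{rz}. The
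corresponding problem for the pro-solvable topology was left open by
Margolis, Sapir and Weil \cite{msw}, and it was not known whether
pro-solvable density is decidable \cite{mst}. Theorem \ref{closed}
solves both problems.

\begin{corollary}\label{algorithm}
  Let $\V$ be as in Theorem \ref{closed} and suppose that membership
  in $\V$ is decidable. Given finitely many elements of $F_n$, one can
  compute a basis of the pro-$\V$ closure of the subgroup they
  generate. In particular, pro-solvable closures are computable.
\end{corollary}

The proofs reduce to a statement about immersions of graphs, Theorem
\ref{graphs}. Its main step is a gluing result, Proposition
\ref{amalgam}, which combines two constructions. In Section
\ref{sec:moves} we build a permutation group in which any relabelling
of a finite set can be carried out by moves that each affect only one
pair of points. This is the only place where the second prime is
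used. In Section \ref{sec:random} we build covers on which these moves
can be performed one at a time.

Several ingredients have antecedents. The use of immersions and fiber
products goes back to Stallings \cite{stallings} and was applied to
this problem in \cite{hpsw}. The connection between closed subgroups
and extensions of partial permutations is developed in
\cite{hl,msw,eg}. The arguments with mod $p$ chains in Section
\ref{sec:connected} are of the kind used by Auinger and Steinberg
\cite{as}. Our induction on the length of tuples parallels the
induction on height in \cite{agm,wise}, and the gluing of labelled
pieces is reminiscent of Agol's coloring argument \cite{agol}. Random
covers of graphs were studied by Amit and Linial \cite{al}. Of these
works, our proofs need only the basic theory from \cite{stallings}.

\section{Preliminaries}\label{sec:prelim}

Graphs are finite, with the exception of Schreier graphs. They may be
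disconnected and may have loops and multiple edges. Each edge $e$ is
oriented from $o(e)$ to $t(e)$, morphisms preserve orientations, and
paths may cross edges in either direction. An \emph{immersion} is a
locally injective morphism.

Let $\Gamma\to X$ be an immersion. We write $\Gamma_v$ for the set of
vertices over a vertex $v$, and $\Gamma|_U$ for the preimage of a
subgraph $U$. A path $w$ starting at $v$ has at most one lift starting
at a given $x\in\Gamma_v$. When this lift exists, we denote its
endpoint by $xw$.

By \cite{stallings}, every finitely generated $H\le F_n$ is the
fundamental group of a finite connected based graph immersed in the
wedge of $n$ circles. We call any such graph a \emph{Stallings graph}
of $H$. It is a subgraph of the Schreier graph on the right cosets of
$H$, and one such graph can be computed from generators of $H$ by
folding.

Until the end of Section \ref{sec:profinite} we fix an
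extension-closed pseudovariety $\V$ and distinct primes $p,q$ with
$\Z/p\Z,\Z/q\Z\in\V$. Thus $\V$ contains all finite $p$-groups and is
closed under finite products. We will use the fact that free groups
are residually finite $p$-groups.

\begin{definition}
  A \emph{$\V$-cover} of $X$ is a finite surjective covering of $X$
  whose monodromy group at every vertex belongs to $\V$.
\end{definition}

A labelling $e\mapsto g_e$ of the edges of $X$ by elements of a group
$G\in\V$ defines a $\V$-cover $X_g$. Its vertices are the pairs
$(v,h)$ with $h\in G$, and the lifts of $e$ go from $(o(e),h)$ to
$(t(e),g_eh)$. We call $h$ the \emph{level} of $(v,h)$.

A cover $\hat X$ \emph{dominates} a cover $X'$ if, whenever
$\hat v\in\hat X$ and $v'\in X'$ lie over the same vertex, the
component of $\hat v$ admits a morphism to $X'$ over $X$ that sends
$\hat v$ to $v'$. The following facts are standard.

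\begin{lemma}\label{covers}
  Pull-backs of $\V$-covers along continuous maps, and compositions of
  $\V$-covers, are $\V$-covers. Any finitely many $\V$-covers of $X$
  are dominated by a single $\V$-cover of the form $X_g$.
\end{lemma}

\begin{proof}
  The monodromy groups of a pull-back are subgroups of the original
  ones. For a composition $X''\to X'\to X$, the monodromy group of
  $X''\to X$ maps onto that of $X'\to X$, and the kernel embeds in a
  product of monodromy groups of $X''\to X'$.

  For the last statement, suppose first that $X$ is connected. Take
  the regular cover corresponding to the intersection of the kernels
  of the given monodromy actions. A spanning tree of $X$ presents it
  in the form $X_g$. In general, use the product of the groups
  obtained for the components of $X$.
\end{proof}

\section{Fiber products of graphs}\label{sec:fiber}

Given an immersion $\Gamma\to X$ and a morphism $X'\to X$, the fiber
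product $\Gamma\otimes_XX'$ is immersed in $X'$. We call it the
\emph{pull-back} of $\Gamma$. To \emph{pass to a cover} means to
replace $X$ by a $\V$-cover and $\Gamma$ by its pull-back. Subgraphs
of $X$ are then replaced by their preimages unless we say otherwise.

\begin{definition}
  An immersion $\Gamma\to X$ is \emph{separated} if every component of
  $\Gamma$ embeds in $X$. Equivalently, $xw=x$ whenever $w$ is a
  closed path and $xw$ is defined. It is \emph{$\V$-separable} if its
  pull-back to some $\V$-cover of $X$ is separated.
\end{definition}

\begin{definition}
  The \emph{local group} of a set $I\subseteq\Gamma_v$ is the group of
  all permutations of $I$ of the form $x\mapsto xw$, where $w$ is a
  closed path at $v$.
\end{definition}

The following theorem is proved in Section \ref{sec:amalgam}.

\begin{theorem}\label{graphs}
  If all local groups of an immersion $\Gamma\to X$ belong to $\V$,
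  then it is $\V$-separable.
\end{theorem}

We will often use the next lemma without mention.

\begin{lemma}\label{basic}
  Let $\Gamma\to X$ be an immersion.
  \begin{enumerate}
  \item If $\Gamma$ is separated, or $\V$-separable, then so is its
    pull-back along any morphism $X'\to X$.
  \item If the pull-back of $\Gamma$ to a $\V$-cover is
    $\V$-separable, then so is $\Gamma$.
  \item If $\Gamma|_U\to U$ is $\V$-separable for a subgraph $U$, then
    after passing to a cover of $X$ the graph $\Gamma|_U$ is
    separated.
  \item If every component of $\Gamma$ is a $\V$-cover of a subgraph
    of $X$, then $\Gamma$ is $\V$-separable.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Items (1) and (2) follow from the definitions and Lemma
  \ref{covers}. In (3), the graph $\Gamma|_U$ becomes separated on a
  cover of the form $U_g$. Extend the labelling to $X$ by putting
  $g_e=1$ outside $U$. In (4), a $\V$-cover of a subgraph $U$ becomes
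  separated on any cover of $U$ that dominates it, and hence on some
  $\V$-cover of $X$ by (3). Take a cover of $X$ that dominates the
  covers obtained in this way for all the components.
\end{proof}

For $k\ge1$ let $\Gamma^{(k)}$ be the subgraph of the $k$-fold fiber
product of $\Gamma$ over $X$ formed by the tuples with distinct
entries. Let $\Gamma^{[k]}$ be its quotient by the permutations of
coordinates, so that the vertices of $\Gamma^{[k]}$ are the
$k$-element subsets of fibers. Both graphs are immersed in $X$, and
both constructions commute with pull-backs.

\begin{definition}
  A \emph{support} of $\Gamma$ is the image in $X$ of a component of
  $\Gamma^{(2)}$. The \emph{star} $\St(e)$ of an edge $e$ of $X$ is
  the union of the closed edge $e$ and all supports containing $e$.
\end{definition}

\begin{lemma}\label{support}
  If $\Gamma^{(2)}$ is separated and $A$ is a support, then
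  $\Gamma|_A$ is separated.
\end{lemma}

\begin{proof}
  Let $w$ be a closed path in $A$ at $v$. A component of
  $\Gamma^{(2)}$ maps isomorphically onto $A$, so $w$ lifts to a
  closed path at some pair $(x,y)$. In particular $xw=x$. If
  $z\in\Gamma_v\setminus\{x\}$ and $zw$ is defined, then
  $(x,z)w=(x,zw)$. Since $\Gamma^{(2)}$ is separated, $zw=z$.
\end{proof}

\section{Connectedness}\label{sec:connected}

Let $K$ be a subgraph of $X$. Consider the vector space over $\Z/p\Z$
with basis the edges outside $K$. Label each edge outside $K$ by
itself and each edge of $K$ by $0$, and denote the resulting
$\V$-cover by $X^K$. Every component of the preimage of $K$ has
constant level and maps isomorphically onto a component of $K$.

\begin{lemma}\label{convex}
  Let $\Delta\to X$ be separated, let $\hat\Delta$ be its pull-back to
  $X^K$, and let $C$ be a component of the preimage of $K$. If two
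  vertices of $\hat\Delta$ lying over $C$ are joined by a path, then
  they are joined by a path lying over $C$.
\end{lemma}

\begin{proof}
  Project the path to a path $\gamma$ in $\Delta$, going from $x$ to
  $x'$. The two given vertices have the same level. Hence the image of
  $\gamma$ in $X$ crosses each edge outside $K$ zero times, counted
  with signs and modulo $p$. The component of $\Delta$ containing
  $\gamma$ embeds in $X$, so the chain of $\gamma$ in
  $C_1(\Delta,\Z/p\Z)$ involves only edges over $K$. The boundary of
  this chain is $x'-x$. Therefore $x$ and $x'$ are joined by a path in
  $\Delta|_K$. Its lift at the first given vertex has constant level,
  so it ends at the second one and lies over $C$.
\end{proof}

If $A\subseteq X$ is a connected subgraph containing $v$, and $\hat v$
is a vertex over $v$ in a cover, then the \emph{elevation} of $A$ at
$\hat v$ is the component of the preimage of $A$ that contains
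$\hat v$.

\begin{lemma}\label{union}
  Let $A_1,\dots,A_r$ be connected subgraphs of $X$ containing a
  vertex $v$, and suppose that each $\Gamma|_{A_i}$ is separated. Then
  there are a $\V$-cover and a vertex $\hat v$ over $v$ such that the
  pull-back of $\Gamma$ is separated over the union of the elevations
  of $A_1,\dots,A_r$ at $\hat v$.
\end{lemma}

\begin{proof}
  By induction it suffices to treat two subgraphs $A$ and $B$. Indeed,
  in the cover given by the case $r-1$, we can take for $A$ the union
  of the first $r-1$ elevations and for $B$ the last one. In this
  proof, whenever we pass to a cover we replace $A$ and $B$ by their
  elevations at a lift of $v$.

  Say that $(A,B)$ is \emph{convex} if any two vertices over $A\cap B$
  that are joined by a path over $A$ are joined by a path over
  $A\cap B$. Pass to $X^B$. By Lemma \ref{convex} applied to
  $\Gamma|_A$, the pair $(A,B)$ is now convex. Next pass to $X^A$,
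  which makes $(B,A)$ convex in the same way. The pair $(A,B)$ remains
  convex. This is because the new $A$ maps isomorphically onto the old
  one, and under this isomorphism the new $A\cap B$ is a union of
  components of the old $A\cap B$.

  Now suppose that two vertices $x,x'$ of one fiber are joined by a
  path over $A\cup B$. Choose such a path that is a concatenation of
  as few segments as possible, each lying over $A$ or over $B$. If
  there are at least two segments, then both endpoints of the first
  one lie over $A\cap B$, unless the number of segments is at least
  three, in which case this is true of the second one. (With exactly
  two segments, use that $x$ and $x'$ lie over the same vertex.) By
  convexity that segment can be replaced by a path over $A\cap B$ and
  absorbed into its neighbor, contrary to minimality. So there is only
  one segment, and $x=x'$.
\end{proof}

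\begin{corollary}\label{stars}
  If $\Gamma^{(2)}$ is separated, then after passing to a cover the
  graph $\Gamma|_{\St(e)}$ is separated for every edge $e$ of the
  cover.
\end{corollary}

\begin{proof}
  After passing to $X^\emptyset$ we may assume that $X$ has no loops,
  so that $\Gamma$ is separated over each closed edge. By Lemma
  \ref{support} it is also separated over each support. For every edge
  $e$, apply Lemma \ref{union} at $o(e)$ to the edge $e$ and the
  supports containing it. This gives a cover $X(e)$ with a vertex
  $v(e)$. Let $\hat X$ dominate all the $X(e)$.

  Let $\hat e$ be an edge of $\hat X$ over $e$. Map its component to
  $X(e)$ so that $o(\hat e)$ goes to $v(e)$. Every support containing
  $\hat e$ is connected and projects into a support containing $e$.
  Hence $\St(\hat e)$ maps into the union of elevations over which the
  pull-back of $\Gamma$ is separated, and Lemma \ref{basic}(1)
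  applies.
\end{proof}

\section{Moves}\label{sec:moves}

\begin{lemma}\label{group}
  For every nonempty finite set $\Lambda$ there are a group $G\in\V$
  acting transitively on a finite set $Y$, and distinct points
  $y_\lambda\in Y$ for $\lambda\in\Lambda$, such that $G$ is generated
  by elements each of which moves at most one of the points
  $y_\lambda$.
\end{lemma}

\begin{proof}
  Let $\F=\F_p(\zeta)$, where $\zeta$ is a primitive $q$-th root of
  unity. Put $T=\F_p^\Lambda$ and let $Y$ be the set of all functions
  $T\to\F$. Define $y_\lambda(c)=c_\lambda$.

  For $\lambda\in\Lambda$ let $\tau_\lambda$ be the permutation of $Y$
  induced by translating $T$ by its $\lambda$-th basis vector. It
  fixes $y_\mu$ for all $\mu\ne\lambda$. For $\beta\in\{0,1\}$ let
  $\rho_\beta$ be the permutation of $Y$ that applies the map
  \[
    z\mapsto\beta+\zeta(z-\beta)
  \]
  to the value of a function at $(\beta,\dots,\beta)\in T$ and leaves
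  all other values alone. Every $y_\lambda$ takes the value $\beta$ at
  that point, so $\rho_\beta$ fixes every $y_\lambda$.

  Let $G$ be generated by $\rho_0$, $\rho_1$ and the $\tau_\lambda$.
  It is a subgroup of the wreath product
  $(\F\rtimes\langle\zeta\rangle)\wr T$, so $G\in\V$. The maps
  $z\mapsto\zeta z$ and $z\mapsto\zeta z+1-\zeta$ generate a group
  containing the translations by the elements $\zeta^i(1-\zeta)$.
  These elements span $\F$ over $\F_p$, so this group is transitive on
  $\F$. Conjugating $\rho_0$ and $\rho_1$ by translations of $T$, we
  can apply both maps to the value at any single point of $T$. Thus
  $G$ is transitive on $Y$.
\end{proof}

Suppose that $G$ acts on $Y$. For two maps $f,f'$ with values in $Y$
and a subset $D$ of their domain, write $f\sim_Df'$ if there is
$g\in G$ such that $f'(s)=gf(s)$ for all $s\in D$.

\begin{definition}
  Let $\{s,t\}$ be a two-element subset of a set $S$. Two maps
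  $f,f':S\to Y$ \emph{differ by a move at $\{s,t\}$} if $f\sim_Df'$
  for every $D\subseteq S$ that does not contain $\{s,t\}$.
\end{definition}

In particular, a map differs from itself by a move at any pair. The
group $\Sym(S)$ acts on maps by $\sigma\cdot f=f\circ\sigma^{-1}$, and
this action takes moves to moves.

\begin{lemma}\label{moves}
  For every finite set $S$ with $|S|\ge2$ there are a group $G\in\V$
  acting on a finite set $Y$ and a nonempty $\Sym(S)$-invariant set
  $\Omega$ of injections $S\to Y$ such that any two elements of
  $\Omega$ are connected by a sequence of moves within $\Omega$.
\end{lemma}

\begin{proof}
  Take $G$, $Y$ and $y_\lambda$ from Lemma \ref{group} with
  $|\Lambda|=|S|+1$. Call a map $S\to Y$ \emph{standard} if it is
  injective and its values are among the $y_\lambda$.

  Suppose that $f:S\to Y$ agrees with a standard map outside a point
  $s$. Let $g$ be one of the generators of $G$, and let $f'$ be
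  obtained from $f$ by replacing $f(s)$ with $gf(s)$. There is
  $t\ne s$ such that $g$ fixes $f(u)$ for all $u\notin\{s,t\}$. Then
  $f'=f$ on $S\setminus\{s\}$ and $f'=gf$ on $S\setminus\{t\}$, so $f$
  and $f'$ differ by a move at $\{s,t\}$. As $G$ is transitive, the
  value of a standard map at one point can therefore be changed
  arbitrarily by a sequence of moves. Since there is a spare
  $y_\lambda$, any standard map can be turned into any other by
  changing one value at a time, staying among standard maps. Hence all
  standard maps are connected by moves.

  To keep the intermediate maps injective, let $G\times G$ act on
  $Y\times Y$. Any two pairs of standard maps are connected by moves
  that first change the first coordinate and then the second. One
  coordinate is standard at each stage, so all the maps $S\to Y\times
  Y$ that occur are injective. Let $\Omega$ consist of the injections
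  that are connected to these pairs by moves through injections.
\end{proof}

\section{Random covers}\label{sec:random}

In this section $\Sigma$ is a finite group and $Z$ is a graph whose
edges carry labels $\sigma_e\in\Sigma$. Covers of $Z$ inherit the
labels. Given a map $\gamma$ from the vertices to $\Sigma$, call an
edge $e$ \emph{good} if $\gamma(t(e))=\sigma_e\gamma(o(e))$, and
\emph{bad} otherwise. The \emph{$R$-ball} about a vertex is the union
of the paths of length at most $R$ starting there. It is a tree if the
girth exceeds $2R$.

\begin{lemma}\label{sparse}
  There is an integer $b\ge1$, depending only on $\Sigma$ and $p$,
  with the following property. For every $R\ge1$ there are a
  $\V$-cover of $Z$ of girth greater than $2R$ and a map $\gamma$ on
  its vertices such that every $R$-ball contains fewer than $b$ bad
  edges.
\end{lemma}

\begin{proof}
  Fix a power $m>1$ of $p$ and a surjection of sets
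  $\pi:\Z/m\Z\to\Sigma$. Choose $b$ so that
  \[
    m\left(1-\tfrac1m\right)^b<1.
  \]
  As free groups are residually $p$, we may assume that the girth of
  $Z$ exceeds $2R$. Start with any $\gamma$. Let $\Phi(Z,\gamma)$ be
  the number of pairs $(z,B)$, where $z$ is a vertex and $B$ is a set
  of $b$ bad edges in the $R$-ball about $z$. It suffices to show that
  a positive value of $\Phi$ can be decreased by passing to a cover
  and choosing a new $\gamma$, since covers do not decrease girth.

  Put $\xi_e=0$ for the good edges, and choose $\xi_e\in\Z/m\Z$
  uniformly and independently for the bad ones. On the cover $Z_\xi$
  define
  \[
    \gamma'(z,i)=\gamma(z)\pi(i).
  \]
  Lifts of good edges are good. Balls of radius $R$ in $Z_\xi$ map
  isomorphically onto balls in $Z$. So every pair counted by
  $\Phi(Z_\xi,\gamma')$ is obtained from a pair $(z,B)$ counted by
  $\Phi(Z,\gamma)$ by lifting the ball about $z$ to the ball about
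  some $(z,i)$.

  Fix $z$, $B$ and $i$, and list the edges $e_1,\dots,e_b$ of $B$ in
  order of nondecreasing distance from $z$. Condition on all the
  variables $\xi_e$ with $e\ne e_j$. Since the ball is a tree, this
  determines whether the lifts of $e_1,\dots,e_{j-1}$ are bad, and it
  determines the level of the endpoint of the lift of $e_j$ nearer to
  $(z,i)$. The level of the other endpoint is uniformly distributed.
  As $\pi$ is onto, the lift of $e_j$ is good with conditional
  probability at least $1/m$. Thus all $b$ lifts are bad with
  probability at most $(1-1/m)^b$. Summing over $z$, $B$ and $i$, we
  get
  \[
    \mathbb{E}\,\Phi(Z_\xi,\gamma')\le
    m\left(1-\tfrac1m\right)^b\Phi(Z,\gamma)<\Phi(Z,\gamma).
  \]
  So some choice of $\xi$ decreases $\Phi$.
\end{proof}

\begin{lemma}\label{section}
  Suppose that $\Sigma$ acts on a nonempty finite connected graph
  $\Omega$, preserving adjacency. Then there are a $\V$-cover $\hat Z$
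  of $Z$ and a map $\phi$ from the vertices of $\hat Z$ to the
  vertices of $\Omega$ such that, for every edge $e$ of $\hat Z$, the
  vertices $\sigma_e\phi(o(e))$ and $\phi(t(e))$ are equal or
  adjacent.
\end{lemma}

\begin{proof}
  Let $d$ be the diameter of $\Omega$. Take $\hat Z$ and $\gamma$ from
  Lemma \ref{sparse} with $R=b(2d+2)$. Let $\delta(z)$ be the distance
  from $z$ to the set of endpoints of bad edges, possibly infinite.
  Let $W$ be the subgraph induced on the vertices with
  $\delta(z)\le d$.

  The graph $W$ is a forest. Otherwise it contains an embedded cycle,
  whose length exceeds $2R$. Choose $b$ vertices on this cycle at
  consecutive intervals of length $2d+2$. They lie on an arc of length
  less than $R$, which is a geodesic by the bound on the girth. So
  their mutual distances are at least $2d+2$. Each of them is within
  distance $d$ of an endpoint of a bad edge. These $b$ bad edges are
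  distinct and lie in the $R$-ball about the first vertex, a
  contradiction.

  Consequently there is a map $\eta$ from the vertices of $W$ to
  $\Sigma$ with $\eta(t(e))=\sigma_e\eta(o(e))$ for every edge of $W$.
  Fix a vertex $\omega$ of $\Omega$. For each $\sigma\in\Sigma$ choose
  vertices
  \[
    \omega=c_\sigma(0),\ c_\sigma(1),\ \dots,\ c_\sigma(d)=\sigma\omega
  \]
  in which consecutive terms are equal or adjacent. Define
  \[
    \phi(z)=
    \begin{cases}
      \eta(z)\,c_{\eta(z)^{-1}\gamma(z)}(\delta(z))
        &\text{if }\delta(z)\le d,\\
      \gamma(z)\,\omega&\text{if }\delta(z)\ge d.
    \end{cases}
  \]
  The two formulas agree when $\delta(z)=d$.

  If $e$ is bad, then $\phi=\eta\omega$ at both endpoints, and so
  $\sigma_e\phi(o(e))=\phi(t(e))$. If $e$ is not in $W$, then it is
  good and $\phi=\gamma\omega$ at both endpoints, with the same
  conclusion. Finally, if $e$ is a good edge of $W$, then
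  $\eta^{-1}\gamma$ takes the same value $\sigma$ at both endpoints
  and $\delta$ changes by at most one. So $\sigma_e\phi(o(e))$ and
  $\phi(t(e))$ are the images under $\eta(t(e))$ of equal or
  consecutive terms of the sequence $c_\sigma$.
\end{proof}

\section{Amalgamation}\label{sec:amalgam}

In this section we prove Theorem \ref{graphs}.

\begin{proposition}\label{amalgam}
  Let $\Gamma\to X$ be an immersion, and let $X$ be the union of
  subgraphs $U_0$ and $U_1$. Suppose that $\Gamma|_{U_0}$ and
  $\Gamma|_{U_1}$ are $\V$-separable and that every support is
  contained in $U_0$ or in $U_1$. Then $\Gamma$ is $\V$-separable.
\end{proposition}

\begin{proof}
  We may assume that both $U_0$ and $U_1$ contain all vertices of $X$.
  Put $K=U_0\cap U_1$. The hypotheses are preserved when we pass to a
  cover, because supports of a pull-back project into supports. By
  Lemma \ref{basic}(3) we may assume that $\Gamma|_{U_0}$ and
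  $\Gamma|_{U_1}$ are separated. Now pass to $X^K$ and apply Lemma
  \ref{convex} to these two immersions. As a result, if $C$ is a
  component of $K$ and $A$ is the component of $U_0$ or of $U_1$
  containing it, then
  \begin{equation}\label{inj}
    \pi_0(\Gamma|_C)\to\pi_0(\Gamma|_A)\quad\text{is injective.}
  \end{equation}

  Let $S$ be a sufficiently large finite set, with $|S|\ge2$. For each
  component $A$ of $U_i$ choose an injection of $\pi_0(\Gamma|_A)$
  into $S$. Together these define a map $\iota_i$ from the vertices of
  $\Gamma$ to $S$, which is injective on fibers and constant along
  edges over $U_i$. By \eqref{inj}, for every component $C$ of $K$
  there is $\sigma_C\in\Sym(S)$ such that
  \begin{equation}\label{match}
    \iota_1=\sigma_C\circ\iota_0\quad\text{on the vertices over }C.
  \end{equation}

  Let $Z$ be the bipartite graph with vertex set
  $\pi_0(U_0)\sqcup\pi_0(U_1)$ and edge set $\pi_0(K)$. The edge $C$
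  goes from the component of $U_0$ containing $C$ to the component of
  $U_1$ containing $C$, and it is labelled by $\sigma_C$. Take $G$,
  $Y$ and $\Omega$ from Lemma \ref{moves}, and regard $\Omega$ as a
  graph whose edges are the moves. Lemma \ref{section} gives a
  $\V$-cover $\hat Z$ and a map $\phi$.

  There is a continuous map $X\to Z$ that sends each component $C$ of
  $K$ to the midpoint of the edge $C$, and each component $A$ of $U_i$
  into the union of the half-edges at the vertex $A$. Pull $\hat Z$
  back along this map. In the resulting $\V$-cover of $X$, the
  components of $U_0$, $U_1$ and $K$ lift homeomorphically, and the
  associated bipartite graph is $\hat Z$. We pass to this cover and
  pull back $\iota_0$ and $\iota_1$. Thus we may assume that $\phi$ is
  defined on $Z$ itself. This means that for every edge $C$ of $Z$,
  going from $A_0$ to $A_1$, the injections
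  \[
    \phi(A_0)\circ\sigma_C^{-1}\quad\text{and}\quad\phi(A_1)
  \]
  differ by a move at some pair $P_C\subseteq S$. Fix one such pair
  for each $C$.

  For a vertex $x$ of $\Gamma$ lying over the component $A$ of $U_i$,
  put
  \[
    f_i(x)=\phi(A)(\iota_i(x))\in Y.
  \]
  The map $f_i$ is injective on fibers and constant along edges over
  $U_i$. By \eqref{match}, for a vertex $v\in C$ and a set
  $D\subseteq\Gamma_v$ we have
  \begin{equation}\label{agree}
    f_0\sim_Df_1\quad\text{unless}\quad P_C\subseteq\iota_1(D).
  \end{equation}
  If $P_C\subseteq\iota_1(\Gamma_v)$, we call the two corresponding
  points of $\Gamma_v$ the \emph{critical pair} at $v$. Its support is
  the image of the component of $\Gamma^{(2)}$ containing it, in
  either order. Put $i(v)=0$ if there is a critical pair at $v$ and
  its support is contained in $U_0$. Put $i(v)=1$ otherwise. Define
  $f=f_{i(v)}$ on $\Gamma_v$. Then $f$ is injective on fibers.

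  \begin{claim}
    For every edge $e$ of $X$ there is $g_e\in G$ such that
    $f(xe)=g_ef(x)$ whenever $xe$ is defined.
  \end{claim}

  \begin{proof}
    Write $v=o(e)$ and $v'=t(e)$. Let $D\subseteq\Gamma_v$ and
    $D'\subseteq\Gamma_{v'}$ be the domain and range of
    $x\mapsto xe$.

    \emph{Case 1:} $e$ lies in $U_j$ but not in $K$. If there is a
    critical pair at $v$ and it lies in $D$, then its support contains
    $e$. This support is then contained in $U_j$ and not in $U_{1-j}$,
    so $i(v)=j$. Otherwise $f_0\sim_Df_1$ by \eqref{agree}. Either way
    $f\sim_Df_j$. In the same way $f\sim_{D'}f_j$. Since
    $f_j(xe)=f_j(x)$ for $x\in D$, the required $g_e$ exists.

    \emph{Case 2:} $e$ lies in a component $C$ of $K$. Then
    $\iota_1$, $f_0$ and $f_1$ are all constant along edges over $e$.
    In particular $\iota_1(D)=\iota_1(D')$. If this set contains
    $P_C$, then $e$ carries the critical pair at $v$ to the critical
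    pair at $v'$. The two pairs have the same support, so $i(v)=i(v')$
    and we take $g_e=1$. Otherwise \eqref{agree} gives $f\sim_Df_0$
    and $f\sim_{D'}f_0$, and we conclude as in Case 1.
  \end{proof}

  Consider the pull-back of $\Gamma$ to $X_g$. By the claim, the map
  $(x,h)\mapsto h^{-1}f(x)$ is constant along its edges. This map is
  also injective on fibers. Hence the pull-back is separated.
\end{proof}

\begin{proposition}\label{pairs}
  If $\Gamma^{(2)}$ is separated, then $\Gamma$ is $\V$-separable.
\end{proposition}

\begin{proof}
  By Corollary \ref{stars} we may assume that $\Gamma$ is separated
  over every star. We show that $\Gamma|_U$ is $\V$-separable for
  every subgraph $U$ of this fixed graph $X$, by induction on the
  number of edges of $U$. This is clear if $U$ has no edges.

  Otherwise choose an edge $e$ of $U$. Let $U_0$ be $U$ with the open
  edge $e$ removed, and let $U_1=U\cap\St(e)$. Then $\Gamma|_{U_0}$ is
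  $\V$-separable by induction, and $\Gamma|_{U_1}$ is separated. A
  support of $\Gamma|_U$ that avoids $e$ lies in $U_0$. One that
  contains $e$ lies in a support of $\Gamma$ containing $e$, and hence
  in $U_1$. So Proposition \ref{amalgam} applies to $\Gamma|_U\to U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{graphs}]
  The hypothesis is preserved when we pass to a cover, since the local
  groups of a pull-back are subgroups of the original ones. We show
  that $\Gamma^{(k)}$ is $\V$-separable, by downward induction on
  $k\ge1$. The case $k=1$ is the theorem. For large $k$ the graph
  $\Gamma^{(k)}$ is empty.

  For the inductive step we may assume that $\Gamma^{(k+1)}$ is
  separated. Put $\Delta=\Gamma^{[k]}$. A vertex of $\Delta^{(2)}$ is
  a pair $(I,J)$ of distinct $k$-element subsets of a fiber. Suppose
  that a closed path $w$ lifts at $(I,J)$. Then $xw$ is defined for
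  all $x\in I\cup J$. As $|I\cup J|\ge k+1$, each such $x$ is an entry
  of a vertex of $\Gamma^{(k+1)}$ at which $w$ lifts, and so $xw=x$.
  Hence $\Delta^{(2)}$ is separated.

  By Proposition \ref{pairs} applied to $\Delta$, we may pass to a
  further cover and assume that $\Delta$ is separated. The map
  $\Gamma^{(k)}\to\Delta$ is a covering, and its monodromy group at a
  vertex $I$ is the local group of $I$. The components of $\Delta$
  embed in $X$. So every component of $\Gamma^{(k)}$ is a $\V$-cover
  of a subgraph of $X$, and Lemma \ref{basic}(4) completes the step.
\end{proof}

\section{Profinite topologies}\label{sec:profinite}

We now prove Theorems \ref{closed} and \ref{roots} and Corollary
\ref{algorithm}.

\begin{proof}[Proof of Theorem \ref{closed}]
  Fix a Stallings graph $\Gamma$ of $H$. We show that (i) and (ii) are
  both equivalent to the following condition:
  \begin{itemize}
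  \item[(iii)] all local groups of $\Gamma$ belong to $\V$.
  \end{itemize}

  (i)$\Rightarrow$(ii) Let $I=\{Hg_1,\dots,Hg_r\}$, with distinct
  cosets. As $H$ is closed, there is a normal subgroup $N$ with
  $F_n/N\in\V$ such that $g_ig_j^{-1}\notin HN$ for $i\ne j$. An
  element of $N$ that preserves $I$ then fixes it pointwise. So the
  group induced on $I$ is a quotient of a subgroup of $F_n/N$. This
  argument does not use finite generation of $H$.

  (ii)$\Rightarrow$(iii) The graph $\Gamma$ is a subgraph of the
  Schreier graph of $H$. Hence its local groups are subgroups of the
  groups in (ii).

  (iii)$\Rightarrow$(i) By Theorem \ref{graphs} and Lemma
  \ref{covers}, there is a normal subgroup $N$ with $F_n/N\in\V$ such
  that the pull-back of $\Gamma$ to the corresponding cover is
  separated. The based component of the pull-back has fundamental
  group $H\cap N$ and embeds in the cover. So $H\cap N$ is a free
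  factor of $N$, and in particular it is the set of fixed points of a
  retraction $N\to N$. The pro-$\V$ topology of $N$ is Hausdorff and
  the retraction is continuous, so $H\cap N$ is closed in this
  topology. Since $\V$ is closed under extensions, this topology is
  the one induced from $F_n$, in which $N$ is closed. Thus $H\cap N$
  is closed in $F_n$, and so is $H$, which is a finite union of its
  cosets.
\end{proof}

\begin{proof}[Proof of Theorem \ref{roots}]
  Let $\V$ be the class of groups whose orders involve only primes
  from $P$. If condition (ii) of Theorem \ref{closed} fails, then some
  $g\in F_n$ induces a permutation of prime order $l\notin P$ on a
  finite set of cosets. So $Hug\ne Hu=Hug^l$ for some $u$. Then
  $ugu^{-1}$ is not in $H$, but its $l$-th power is. Conversely,
  suppose that $g\notin H$ and $g^l\in H$ for a prime $l\notin P$.
  Then $g$ induces an $l$-cycle on $\{H,Hg,\dots,Hg^{l-1}\}$, and (ii)
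  fails.
\end{proof}

\begin{proof}[Proof of Corollary \ref{algorithm}]
  Let $\overline H$ be the closure of the given subgroup $H$. We
  maintain a Stallings graph $\Gamma$ of a subgroup lying between $H$
  and $\overline H$, starting with a Stallings graph of $H$. Its local
  groups are the monodromy groups of the finite coverings
  $\Gamma^{(k)}\to\Gamma^{[k]}$, so they can be computed. If they all
  belong to $\V$, then $\pi_1(\Gamma)$ is closed by the implication
  (iii)$\Rightarrow$(i). It then equals $\overline H$, and a spanning
  tree gives a basis.

  Otherwise the local group $Q$ of some set $I$ is not in $\V$.
  Compute the smallest normal subgroup $Q_0$ with $Q/Q_0\in\V$, which
  is nontrivial. The graph $\Gamma$ maps to the Schreier graph of
  $\overline H$, and $Q$ acts on the image of $I$. By the implication
  (i)$\Rightarrow$(ii) for $\overline H$, the subgroup $Q_0$ acts
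  trivially on this image. Identify two distinct vertices in one
  $Q_0$-orbit and fold. The new graph still maps to the Schreier graph
  of $\overline H$ and has fewer vertices, so the procedure
  terminates.
\end{proof}

\section{Extending partial automorphisms}\label{sec:eppa}

We recall the definition from \cite{hpsw}, in an equivalent form.

\begin{definition}
  Let $L$ be a set of primes. An \emph{$L$-hypertournament} is a set
  with a relation $R_l$ on $l$-tuples of distinct elements for each
  $l\in L$, subject to the following condition. For every $l\in L$ and
  every $l$-element subset $I$, the set of enumerations of $I$ that
  belong to $R_l$ is nonempty and contains no entire orbit of an
  $l$-cycle in $\Sym(I)$.
\end{definition}

An automorphism of order $l\in L$ would act as an $l$-cycle on some
$l$-element set, which the definition forbids. So the order of the
automorphism group of a finite $L$-hypertournament is divisible by no
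prime in $L$.

\begin{proof}[Proof of Theorem \ref{main}, sufficiency]
  Suppose that two primes $p\ne q$ lie outside $L$. Let $\V$ be the
  class of groups of order divisible by no prime in $L$, and let $M$
  be a finite $L$-hypertournament.

  Choose a representative $A$ of each isomorphism type of
  substructures of $M$. For each substructure $B$ choose an
  isomorphism $\alpha_B:A_B\to B$ from its representative. Let
  $Q\in\V$ be the product of the groups $\Aut(A)$, and view each
  factor as a subgroup of $Q$.

  Define a graph $X$ as follows. Its vertices are the elements
  $u\in Q$ and the pairs $(A,u\Aut(A))$. For each $u$ and $B$ there is
  an edge $(u,B)$ from $u$ to $(A_B,u\Aut(A_B))$. This graph is
  connected, because the factors generate $Q$.

  Next define an immersion $\Gamma\to X$. The fiber over $u$ is
  $\{u\}\times M$. The fiber over $(A,u\Aut(A))$ is the quotient of
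  $u\Aut(A)\times A$ by the identifications
  $(u\theta,a)=(u,\theta a)$ for $\theta\in\Aut(A)$. The edges over
  $(u,B)$ join $(u,\alpha_B(a))$ to the class of $(u,a)$, for
  $a\in A_B$. Thus each fiber is a copy of $M$ or of some $A$, and
  edges induce partial isomorphisms between fibers. The group $Q$ acts
  on $X$ and $\Gamma$ by left multiplication, preserving the
  structures on the fibers. The stabilizer of the vertex $(A,\Aut(A))$
  acts faithfully on its fiber as the full automorphism group.

  The local groups of $\Gamma$ consist of automorphisms of
  substructures of fibers, so they belong to $\V$. By Theorem
  \ref{graphs} there is a normal subgroup $N$ of $\pi_1(X)$, with
  quotient in $\V$, such that the pull-back $\Gamma'$ to the
  corresponding cover $X'$ is separated. Intersecting the finitely
  many images of $N$ under automorphisms of $\pi_1(X)$, we may assume
  that $N$ is characteristic. Let $X''$ be the cover corresponding to
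  the characteristic subgroup $[N,N]N^p$, and let $\Gamma''$ be the
  pull-back to $X''$.

  Every element of $Q$ lifts to an automorphism of $X''$. The group
  $G$ of all these lifts maps onto $Q$ with kernel the deck group, so
  $G\in\V$. It acts on $\Gamma''$, and hence on the finite set
  \[
    M'=\pi_0(\Gamma'').
  \]
  Fix a vertex $v$ of $X''$ over $1\in Q$ and identify its fiber with
  $M$. As $\Gamma''$ is separated, this embeds $M$ in $M'$.

  \begin{claim}\label{orbits}
    If $g\in G$ takes elements $x_1,\dots,x_r$ of $M$ to elements
    $y_1,\dots,y_r$ of $M$ in its action on $M'$, then
    $x_j\mapsto y_j$ is a partial automorphism of $M$.
  \end{claim}

  \begin{proof}
    The element $g$ maps the fiber over $v$ isomorphically onto the
    fiber over $gv$. By assumption there are paths in $\Gamma''$ from
    the vertices $y_j$ to the vertices $gx_j$. Their projections to
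    $X''$ all go from $v$ to $gv$. By the choice of $X''$, their
    projections to $X'$ therefore define one and the same chain in
    $C_1(X',\Z/p\Z)$.

    The $j$-th path projects into a component $\Delta_j$ of $\Gamma'$,
    and $\Delta_j$ embeds in $X'$. So the chain involves only edges in
    the intersection of the images of the $\Delta_j$. Considering its
    boundary, we find a path $w$ in this intersection from the image
    of $v$ to the image of $gv$. The lift of $w$ to $\Delta_j$ joins
    the images of $y_j$ and $gx_j$. Since paths induce partial
    isomorphisms between fibers, the claim follows.
  \end{proof}

  For $l\in L$ define $R_l$ on $M'$ as follows. Include all
  $G$-translates of the tuples that belong to $R_l$ in $M$. In
  addition, for each $G$-orbit of $l$-element subsets that contains no
  subset of $M$, choose one enumeration of one of its members and
  include all $G$-translates of this enumeration. Then $G$ acts by
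  automorphisms, and $M$ is a substructure of $M'$ by Claim
  \ref{orbits}.

  Translates of subsets of $M$ therefore satisfy the condition in the
  definition. On any other $l$-element set $I$, the enumerations in
  $R_l$ form a single orbit of the stabilizer of $I$ in $G$. If they
  included an orbit of an $l$-cycle, then this cycle would be induced
  by an element of $G$. That is impossible, as $l$ does not divide
  $|G|$. Hence $M'$ is an $L$-hypertournament.

  Finally, for a substructure $B$ of $M$ let $v_B$ be the endpoint of
  the lift of the edge $(1,B)$ at $v$. This lift identifies $B$ with
  the fiber over $v_B$, compatibly with the maps to $M'$. Let
  $\varphi:B\to B'$ be a partial automorphism. Then $v_B$ and $v_{B'}$
  lie over the same vertex $(A,\Aut(A))$ of $X$. Each element of the
  stabilizer $\Aut(A)$ of this vertex has exactly one lift taking
  $v_B$ to $v_{B'}$. These lifts induce every isomorphism between the
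  two fibers exactly once. So there is a unique $\hat\varphi\in G$
  that takes $v_B$ to $v_{B'}$ and induces $\varphi$. Its action on
  $M'$ extends $\varphi$, and uniqueness gives
  $\widehat{\psi\varphi}=\hat\psi\hat\varphi$ whenever the domain of
  $\psi$ is $B'$.
\end{proof}

\section{A counterexample}

It remains to consider the sets $L$ that omit at most one prime. When
exactly one prime is omitted, the failure of the Hrushovski property
is due to Huang, Pawliuk, Sabok and Wise \cite{hpsw}; see also
\cite{eg}. We include a short argument that uses three points.

\begin{proof}[Proof of Theorem \ref{main}, necessity]
  Let $M=\{0,1,2\}$, with each $R_l$ consisting of the increasing
  $l$-tuples. This is an $L$-hypertournament. Suppose that its partial
  automorphisms
  \[
    (0,1)\mapsto(1,2)\qquad\text{and}\qquad(0,1)\mapsto(0,2)
  \]
  extend to automorphisms $g$ and $h$ of a finite $L$-hypertournament.
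  As $L$ omits at most one prime, the group $G=\langle g,h\rangle$ has
  prime power order, and so it is nilpotent. The stabilizer of $0$
  contains $h$ and $g^{-2}hg$, which generate $G$ modulo its
  commutator subgroup. A subgroup of a nilpotent group with this
  property is the whole group. This contradicts $g(0)=1$.
\end{proof}

\end{document}
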